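\documentclass[11pt,letterpaper]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\makeatletter
\def\blfootnote{\xdef\@thefnmark{}\@footnotetext}
\makeatother

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}

\newcommand{\Ker}{{\rm Ker}\,}
\newcommand{\e}{\varepsilon}
\newcommand{\rg}{{\rm RG}}
\newcommand{\cost}{{\rm cost}}
\newcommand{\df}{{\rm def}}
\newcommand{\Alt}{{\rm Alt}}
\newcommand{\bt}{\beta_1^{(2)}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\renewcommand{\phi}{\varphi}
\renewcommand{\ll}{\langle\hspace{-.7mm}\langle}
\newcommand{\rr}{\rangle\hspace{-.7mm}\rangle}

\begin{document}

\title{Torsion groups with prescribed rank gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every non-negative real number is the rank gradient of an
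infinite finitely generated residually finite torsion group, and we compute
the cost and the first $L^2$-Betti number of these groups. We also construct
a (non-torsion) finitely generated residually finite group that has cost $1$
and positive rank gradient.
\end{abstract}

\blfootnote{\textbf{Keywords.} Rank gradient, torsion group, residual
finiteness, cost, $L^2$-Betti number, small cancellation.}
\blfootnote{\textbf{2020 Mathematics Subject Classification.} 20F69, 20E26,
20F50, 20F06, 37A20.}

\section{Introduction}

The purpose of this paper is to determine which numbers occur as rank
gradients of residually finite torsion groups, and to compare the rank
gradient with two related invariants.

Let $d(H)$ be the least number of generators of a group $H$. Following
Lackenby \cite{L}, one defines the {\it rank gradient} of a finitely
generated group $G$ by
$$
\rg(G)=\inf_{[G:H]<\infty}\frac{d(H)-1}{[G:H]}.
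$$
If $G$ is infinite and residually finite, results of Ab\'ert--Nikolov
\cite{AN} and Gaboriau \cite{G02} give
\begin{equation}\label{ineq}
\rg(G)\ge \cost(G)-1\ge \bt(G),
\end{equation}
where $\cost(G)$ is the infimum of the costs of essentially free
probability measure preserving (p.m.p.) actions of $G$, and $\bt(G)$ is the
first $L^2$-Betti number.

For an infinite sequence of primes $\Pi=(p_1,p_2,\ldots)$, put
$\delta_0^\Pi(G)=G$ and
$\delta_i^\Pi(G)=[\delta_{i-1}^\Pi(G),\delta_{i-1}^\Pi(G)]
(\delta_{i-1}^\Pi(G))^{p_i}$. The group $G$ is called {\it $\Pi$-graded} if
these subgroups intersect trivially. For finitely generated groups this
implies residual finiteness.

Residually finite torsion groups with positive rank gradient were found by
Osin \cite{O} and Schlage-Puchta \cite{SP}. Osin proved that a finitely
presented group $G$ of deficiency $\df(G)\ge 2$ has, for all $\Pi$ and
$\e>0$, an infinite $\Pi$-graded torsion quotient of rank gradient at least
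$\df(G)-1-\e$. Later L\"uck and Osin \cite{LO} obtained $d$-generated
residually finite $p$-groups with $\bt\ge d-1-\e$. Kionke and Schesler
\cite{KS} obtained hereditarily just infinite $\Pi$-graded torsion groups
with the same bound when the primes in $\Pi$ are distinct. Pappas \cite{P}
showed that the mod $p$ homology gradient of a residually finite $p$-group
can be any positive real number. He recorded the corresponding statement for
the rank gradient of finitely generated groups as a conjecture, noting that
no irrational value was known.

All these results estimate the rank gradient from below. They do not compute
it, because a group may need many more generators than its homology does.
Our main result gives exact values.

\begin{thm}\label{main}
Let $\Pi$ be an infinite sequence of primes, $d\ge 2$ an integer, and
$\alpha\in[0,d-1)$. Then there is an infinite $d$-generated $\Pi$-graded
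torsion group $Q$ such that
\begin{equation}\label{eq}
\rg(Q)=\cost(Q)-1=\bt(Q)=\alpha .
\end{equation}
\end{thm}

No other values are possible. Indeed, in an infinite $d$-generated residually
finite torsion group some generator $x$ has order $m>1$, and it keeps this
order modulo a finite index normal subgroup $N$. The relation $x^m=1$ makes
one of the Schreier generators of $N$ redundant, so the rank gradient is less
than $d-1$. Taking $\Pi=(p,p,\ldots)$, we obtain Pappas' conjecture in a
strong form.

\begin{cor}
For every prime $p$, every real number $\alpha\ge0$ is the rank gradient of
an infinite finitely generated residually finite $p$-group.
\end{cor}

Theorem \ref{main} is obtained by applying the next result to a free group.
Part (a) sharpens Osin's theorem, and parts (b) and (c) make no assumption on
the deficiency.

\begin{thm}\label{quot}
Let $G$ be a finitely presented group, $\Pi$ an infinite sequence of primes,
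and $\alpha\ge0$. In each of the following cases $G$ has an infinite torsion
quotient $Q$ satisfying {\rm (\ref{eq})}.
\begin{enumerate}
\item[(a)] $\alpha<\df(G)-1$. Here $Q$ can be chosen $\Pi$-graded.
\item[(b)] $G$ is $\Pi$-graded and $\alpha<\bt(G)$. Again $Q$ can be chosen
$\Pi$-graded.
\item[(c)] $G$ is residually finite and $\alpha<\bt(G)$. Here $Q$ can be
chosen virtually $\Pi$-graded.
\end{enumerate}
\end{thm}

As in \cite{O}, we impose power relations one at a time, and as in \cite{P}
we approach $\alpha$ by small steps. The new ingredient is an upper bound for
the number of generators, which we derive from Kielak's work on virtual
fibring \cite{K}.

In view of (\ref{eq}), one may ask whether the three invariants in
(\ref{ineq}) always coincide. This question appears in \cite{O}; see also
\cite{EL,DS}. We show that they do not.

\begin{thm}\label{strict}
There is a finitely generated residually finite group $\Gamma$ such that
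$\rg(\Gamma)\ge 1/500$, while $\cost(\Gamma)=1$ and $\bt(\Gamma)=0$.
\end{thm}

The rank gradient of $G$ {\it along a chain} $N_1\ge N_2\ge\ldots$ of finite
index subgroups is the limit of $(d(N_i)-1)/[G:N_i]$. Our construction also
settles the question of Ab\'ert and Nikolov \cite{AN} about its dependence on
the chain.

\begin{cor}\label{chains}
There is a finitely generated group with two chains of finite index normal
subgroups, both with trivial intersection, such that the rank gradient is
zero along one of them and positive along the other.
\end{cor}

The starting point for Theorem \ref{strict} is the recent example of a group
without fixed price \cite{OAI}. From that paper we borrow the use of an
amalgam with a direct product, the height argument for the upper bound on
cost, and the passage to an auxiliary group whose rank is estimated by the
method of Arzhantseva and Olshanskii \cite{AO}. The lower bound in \cite{OAI}
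concerns a Bernoulli action and uses random permutations. We need a bound in
{\it every} finite quotient. We get it from property (T) and an infinite
family of relations, and this requires a different rank estimate.

The group $\Gamma$ contains free subgroups, and we have not been able to
combine Theorems \ref{main} and \ref{strict}.

\begin{prob}
Is there an infinite finitely generated residually finite torsion group $Q$
with $\rg(Q)>\bt(Q)$?
\end{prob}

\section{Preliminaries}

We write $\ll S\rr$ for the normal closure of $S$. By $b_1$ we denote the
first rational Betti number of a group or a graph. Parts (a) and (b) of the
following lemma are standard consequences of the Reidemeister--Schreier
process; see \cite[Section 2]{O}.

\begin{lem}\label{NS}
Let $L\le H$ be finite index subgroups of a finitely generated group $G$.
\begin{enumerate}
\item[(a)] $(d(L)-1)/[G:L]\le (d(H)-1)/[G:H]$.
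\item[(b)] If $G$ is finitely presented, then
$b_1(L)-1\ge\df(L)-1\ge(\df(G)-1)[G:L]$.
\item[(c)] If $L$ is normal and $g\in G$ has order $m$ modulo $L$, then
$b_1(L/\ll g^m\rr)\ge b_1(L)-[G:L]/m$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of {\rm (c)}]
The normal closure of $g^m$ in $G$ is normally generated in $L$ by
$[G:\langle g\rangle L]=[G:L]/m$ conjugates of $g^m$.
\end{proof}

We will use a torsion-free variant of the series $\delta_i^\Pi$. For a
finitely generated group $H$, let $\kappa(H)$ be the kernel of the map
$H\to H_1(H;\Q)$. Set $\rho_0^\Pi(H)=H$ and
$$
\rho_i^\Pi(H)=\kappa\big(\rho_{i-1}^\Pi(H)\big)
\big(\rho_{i-1}^\Pi(H)\big)^{p_i},\qquad
\rho_\omega^\Pi(H)=\bigcap_i\rho_i^\Pi(H).
$$
Each $\rho_i^\Pi(H)$ is characteristic and of finite index. We drop $\Pi$
from the notation when it is clear.

\begin{lem}\label{rho}
\begin{enumerate}
\item[(a)] Every homomorphism $H\to H'$ of finitely generated groups sends
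$\rho_i(H)$ into $\rho_i(H')$.
\item[(b)] $\delta_i(H)\le\rho_i(H)$.
\item[(c)] For every homomorphism $\psi\colon\rho_i(H)\to\Z$ and $j\ge i$, we
have $\psi(\rho_j(H))=p_{i+1}\cdots p_j\,\psi(\rho_i(H))$.
\item[(d)] Let $\overline H=H/\rho_\omega(H)$. Then
$\rho_i(\overline H)=\rho_i(H)/\rho_\omega(H)$ and
$b_1(\rho_i(\overline H))=b_1(\rho_i(H))$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (a)--(c) are immediate by induction. By (c), every homomorphism
$\rho_i(H)\to\Z$ vanishes on $\rho_\omega(H)$. Thus
$\rho_\omega(H)\le\kappa(\rho_i(H))$ for all $i$, and (d) follows.
\end{proof}

A chain $H=H_0\ge H_1\ge\ldots$ of finite index normal subgroups is an {\it
RFRS chain} if $\bigcap H_i=\{1\}$ and $\kappa(H_i)\le H_{i+1}$ for all $i$.
The {\it Novikov ring} of a homomorphism $\psi\colon H\to\Z$ consists of the
formal sums of elements of $H$, with rational coefficients, that have
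finitely many terms in $\psi^{-1}(-\infty,t]$ for each $t$.

\begin{thm}[Kielak, Jaikin-Zapirain]\label{nov}
Let $(H_i)$ be an RFRS chain in a non-trivial finitely generated group $H$.
Let $A$ be a square matrix over $\Q H$ whose image under the augmentation
$\Q H\to\Q$ is invertible. Then there exist $i$ and an epimorphism
$\psi\colon H_i\to\Z$ such that $A$, regarded as a matrix over $\Q H_i$, is
invertible over the Novikov ring of $\psi$.
\end{thm}

Indeed, the Linnell skew field of $H$ is the universal field of fractions of
$\Q H$ \cite[Corollary 1.3]{J}, so $A$ is invertible over it. Now apply
\cite[Theorem 5.2]{K} to the two-term complex defined by $A$. It yields a
finite index subgroup and a non-empty open set of characters for which the
Novikov homology vanishes. The subgroup constructed in the proof of that
theorem is a term of the given RFRS chain. Another treatment can be found in
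\cite{OS}.

The next lemma turns this into a bound for the number of generators. The
argument is a relative version of the usual passage from Novikov homology to
the Bieri--Neumann--Strebel invariant.

\begin{lem}\label{upper}
Let $H\ne\{1\}$ be a finitely generated group with
$\rho_\omega(H)=\{1\}$, and let $H_j=\rho_j(H)$. Then
$$
\lim_{j\to\infty}\frac{d(H_j)-1}{[H:H_j]}\le b_1(H)-1 .
$$
\end{lem}

\begin{proof}
Let $b=b_1(H)$. Choose generators $x_1,\ldots,x_d$ of $H$ such that
$x_1,\ldots,x_b$ give a basis of $H_1(H;\Q)$. We may assume $d>b$. Call an
edge of the Cayley graph {\it basic} if its label is one of
$x_1,\ldots,x_b$, and {\it extra} otherwise.

For each $l>b$ there is a relation in which $x_l$ has non-zero exponent sum
and the other generators $x_{l'}$, $l'>b$, have exponent sum zero. These
relations define $1$-cycles in the Cayley graph. Project them to the free
$\Q H$-module spanned by the extra edges. The projections are the rows of a
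square matrix $A$ whose augmentation is diagonal and invertible. Let $i$ and
$\psi$ be given by Theorem \ref{nov}.

Fix representatives of the $H_i$-orbits of extra edges. For a representative
$e$ and $h\in H_i$, define the {\it height} of $he$ to be $\psi(h)$.
Truncating the inverse of $A$, we get a matrix $B$ over $\Q H_i$ such that
all entries of $BA-I$ are supported on $\psi^{-1}[1,c]$, for some integer
$c\ge1$. Hence each extra edge $e$, of height $t$ say, occurs with
coefficient $1$ in a finitely supported $1$-cycle whose other extra edges
have heights in $[t+1,t+c]$. An edge in the support of a $1$-cycle cannot be
a bridge of that support. So the ends of $e$ are joined by a path made of
basic edges and extra edges with heights in $[t+1,t+c]$.

Let $j$ be so large that $q=p_{i+1}\cdots p_j>c$. Let $Y$ be the spanning
subgraph formed by all basic edges and by the extra edges of height
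$0,\ldots,c-1$ modulo $q$. Considering heights $q-1,q-2,\ldots,c$ modulo $q$
in this order, we see that the ends of every extra edge are joined in $Y$.
Thus $Y$ is connected. It is $H_j$-invariant by Lemma \ref{rho}(c), so $H_j$
is a quotient of $\pi_1(H_j\backslash Y)$. The graph $H_j\backslash Y$ has
$[H:H_j]$ vertices and $(b+(d-b)c/q)[H:H_j]$ edges. Therefore
$$
\frac{d(H_j)-1}{[H:H_j]}\le b-1+\frac{(d-b)c}{q},
$$
and $q\to\infty$ as $j\to\infty$.
\end{proof}

Finally, we need three facts about $L^2$-Betti numbers.

\begin{thm}\label{l2}
Let $G$ be a finitely generated group.
\begin{enumerate}
\item[(a)] {\rm (L\"uck--Osin \cite{LO})} For every chain $(N_i)$ of finite
index normal subgroups with trivial intersection,
$\bt(G)\ge\limsup b_1(N_i)/[G:N_i]$.
\item[(b)] {\rm (L\"uck \cite{Lu})} If, in addition, $G$ is finitely
presented, then $\bt(G)=\lim b_1(N_i)/[G:N_i]$.
\item[(c)] {\rm (Pichot \cite{Pi})} If $R_1\le R_2\le\ldots$ are normal
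subgroups of $G$ with union $R$, then $\bt(G/R)\ge\limsup\bt(G/R_k)$.
\end{enumerate}
\end{thm}

\section{Torsion groups with prescribed rank gradient}

By a {\it triple} $T=(G,N,\Pi)$ we mean a finitely generated group $G$, a
finite index normal subgroup $N$, and an infinite sequence of primes $\Pi$.
A normal subgroup $L$ of $G$ is {\it admissible} if
$\rho_i^\Pi(N)\le L\le N$ for some $i$. We set
$$
\mu(T)=\inf\left\{\frac{b_1(L)-1}{[G:L]}\;:\;L\text{ is admissible}\right\}.
$$
We will deduce Theorem \ref{quot} from the following.

\begin{thm}\label{main1}
Let $T=(G,N,\Pi)$ be a triple and $0\le\alpha<\mu(T)$. Then $G$ has a normal
subgroup $R\le N$ such that $N/R$ is $\Pi$-graded and $Q=G/R$ is an infinite
torsion group satisfying {\rm (\ref{eq})}.
\end{thm}

The proof uses two ways of passing from $T$ to a new triple
$T'=(G',N',\Pi')$.

\begin{enumerate}
\item[(M1)] Choose an admissible $L$, say $L\ge\rho_i^\Pi(N)$. Put $G'=G$,
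$N'=L$, and $\Pi'=(p_{i+1},p_{i+2},\ldots)$.
\item[(M2)] Choose $g\in G$ and let $m$ be its order modulo $N$. Put
$G'=G/\ll g^m\rr$, $N'=N/\ll g^m\rr$, and $\Pi'=\Pi$.
\end{enumerate}

By Lemma \ref{rho}(a), in both cases
\begin{equation}\label{cont}
\rho_j^{\Pi'}(N')\ \text{ contains the image of }\ \rho_{i+j}^\Pi(N)\
\text{ for all } j,
\end{equation}
where $i=0$ for (M2). So admissible subgroups for $T'$ pull back to
admissible subgroups for $T$. In case (M2), $g$ has order exactly $m$ modulo
each such preimage. Using Lemma \ref{NS}(c), we obtain
\begin{equation}\label{loss}
\mu(T')\ge\mu(T)\ \text{ for (M1)},\qquad
\mu(T')\ge\mu(T)-1/m\ \text{ for (M2)}.
\end{equation}

\begin{lem}\label{down}
Suppose that $0\le\alpha<\mu(T)$ and $\e>0$. Then finitely many moves lead
from $T$ to a triple $T'=(G',N',\Pi')$ such that $\mu(T')>\alpha$,
$[G':N']>[G:N]$, and
$$
d\big(N'/\rho_\omega^{\Pi'}(N')\big)-1\le(\alpha+\e)[G':N'].
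$$
\end{lem}

\begin{proof}
Since $\mu(T)>0$, we have $b=b_1(N)\ge2$. Choose $q=p_1\cdots p_i>2/\e$ and
let $L=\kappa(N)N^q$. Then $N/L\cong(\Z/q\Z)^b$, and $L$ is admissible by
Lemma \ref{rho}(c).

We claim that $H_1(L;\mathbb C)$ is spanned by the classes $[g^q]$, where $g$
runs over the elements of $N$ of order $q$ modulo $L$. The span of these
classes is invariant under the finite abelian group $N/L$. If it is proper,
it is annihilated by a non-zero functional $\phi$ on which $N/L$ acts through
a character $\chi$. As $b\ge2$, some $g\in N$ of order $q$ modulo $L$ lies in
$\Ker\chi$. For every $y\in L$, the class $[(gy)^q]-[g^q]$ is the sum of the
$q$ translates of $[y]$ by $\langle g\rangle L/L$. Hence $0=q\phi([y])$ and
$\phi=0$. This contradiction proves the claim.

Choose $g_1,\ldots,g_s$ as above so that the classes $[g_l^q]$ span. Apply
(M1) with $L$, and then apply (M2) with $g_1,\ldots,g_s$ in turn. Before
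these applications of (M2) we have $\mu>\alpha$. After all of them the image
of $L$ has $b_1=0$, so $\mu<0$. By (\ref{loss}), each step lowers $\mu$ by at
most $1/q<\e/2$. Hence one of the triples on the way satisfies
$\alpha<\mu<\alpha+\e/2$.

We stop at this triple. One application of (M1) then gives a triple
$(G',M,\Xi)$ with $\mu>\alpha$ and
$$
b_1(M)-1<(\alpha+\e/2)[G':M].
$$
By Lemma \ref{rho}(d), Lemma \ref{upper} applies to
$H=M/\rho_\omega^\Xi(M)$, and $b_1(H)=b_1(M)$. It shows that the required
inequality holds after applying (M1) with $N'=\rho_j^\Xi(M)$ for $j$ large.
This last move does not change the subgroup $\rho_\omega$. Finally,
$[G':N']\ge[G:L]>[G:N]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $G=\{g_1,g_2,\ldots\}$. We construct triples $T_k=(G_k,N_k,\Pi_k)$, where
$T_0=T$ and each $T_k$ is obtained from $T_{k-1}$ by finitely many moves. Let
$M_k$ and $R_k$ be the preimages in $G$ of $N_k$ and
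$\rho_\omega^{\Pi_k}(N_k)$. By (\ref{cont}),
$$
R_0\le R_1\le\ldots\le M_1\le M_0=N .
$$
For $k\ge1$ we will ensure the following.
\begin{enumerate}
\item[(a)] $\mu(T_k)>\alpha$.
\item[(b)] Some positive power of $g_k$ lies in $R_k$.
\item[(c)] Either $g_k\in R_k$ or $g_k\notin M_k$.
\item[(d)] $M_k\ne M_{k-1}$ and $d(M_k/R_k)-1\le(\alpha+1/k)[G:M_k]$.
\end{enumerate}

Suppose that $T_{k-1}$ has been constructed. If the orders of $g_k$ modulo
the subgroups $\rho_i(N_{k-1})$ are bounded, then a power of $g_k$ already
lies in $R_{k-1}$. Otherwise, apply (M1) with $\rho_i(N_{k-1})$, where $i$ is
so large that this order $m$ satisfies $1/m<\mu(T_{k-1})-\alpha$, and then
apply (M2) with $g_k$. In both cases we achieve (b), and $\mu>\alpha$ by
(\ref{loss}).

Next, if the image of $g_k$ is not in the current subgroup $\rho_\omega$, it
lies outside some $\rho_i$, and we apply (M1) with that subgroup. This gives
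(c). Conditions (b) and (c) are preserved by further moves. Lemma \ref{down}
now gives (a) and (d), completing the inductive step.

By (c), we have $\bigcup R_k=\bigcap M_k$. Denote this subgroup by $R$ and
put $Q=G/R$. The group $Q$ is residually finite, torsion by (b), and infinite
by (d). By (\ref{cont}) and Lemma \ref{rho}(b), each $M_k$ contains some
$\delta_i^\Pi(N)$. Hence $N/R$ is $\Pi$-graded.

The subgroup $M_k/R$ has index $[G:M_k]$ in $Q$ and is a quotient of
$M_k/R_k$. So (d) implies $\rg(Q)\le\alpha$. On the other hand, the images of
the subgroups $\rho_i(N_k)$ in $G/R_k$ intersect trivially. By Theorem
\ref{l2}(a) and Lemma \ref{rho}(d),
$$
\bt(G/R_k)\ge\limsup_{i\to\infty}\frac{b_1(\rho_i(N_k))}{[G_k:\rho_i(N_k)]}
\ge\mu(T_k)>\alpha .
$$
Theorem \ref{l2}(c) gives $\bt(Q)\ge\alpha$, and (\ref{eq}) follows from
(\ref{ineq}).
\end{proof}

\begin{proof}[Proof of Theorems \ref{quot} and \ref{main}]
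In case (a), Lemma \ref{NS}(b) gives $\mu(G,G,\Pi)\ge\df(G)-1>\alpha$, and
Theorem \ref{main1} applies. For $G$ free of rank $d$, this proves Theorem
\ref{main}.

In case (b), let $N_n=\delta_n^\Pi(G)$ and $\Pi_n=(p_{n+1},p_{n+2},\ldots)$.
In case (c), let $N_n$ be the intersection of all subgroups of index at most
$n$, and let $\Pi_n=\Pi$. In both cases $\bigcap N_n=\{1\}$, and every
admissible subgroup for $T_n=(G,N_n,\Pi_n)$ contains some $N_{n'}$.

Fix $\alpha'$ with $\alpha<\alpha'<\bt(G)$. Suppose that $\mu(T_n)\le\alpha$
for all $n$. Then there are admissible subgroups $L_n\le N_n$ with
$b_1(L_n)-1<\alpha'[G:L_n]$. Some subsequence of $(L_n)$ is a chain with
trivial intersection. Since $G$ is infinite, this contradicts Theorem
\ref{l2}(b). So Theorem \ref{main1} applies to some $T_n$. In case (b) we
have $\delta_{n+i}^\Pi(Q)=\delta_i^{\Pi_n}(N_n/R)$, so $Q$ is $\Pi$-graded.
\end{proof}

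\section{A group of cost one with positive rank gradient}

We begin with a lower bound for the rank of a small cancellation group. Let
$H=\langle X\mid\mathcal R\rangle$, where $X$ is finite and $\mathcal R$ is a
possibly infinite set of cyclically reduced words of length at least $200$.
We assume $C'(1/200)$ in the following form: a subword of a cyclic word
$r\in\mathcal R$ that occurs at two different places in the cyclic words
$\mathcal R^{\pm1}$ has length less than $|r|/200$. In particular, no relator
is a proper power.

Below, a {\it graph} is a finite connected graph whose oriented edges are
labeled by $X$ and which is folded in the sense of Stallings. A {\it cell} is
a closed path labeled by an element of $\mathcal R$. A {\it segment} is a
reduced path whose inner vertices have degree $2$. A cell $c$ is {\it loose}
if, as a cyclic path, it contains a segment of length greater than $|c|/50$.

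\begin{lem}\label{rank}
Let $D<|X|$. Suppose that every graph $\Delta$ with $b_1(\Delta)\le D$,
without vertices of degree $1$ and without loose cells, has at most
$b_1(\Delta)/2$ cells. Then $2d(H)+1>D$.
\end{lem}

\begin{proof}
Let $k=d(H)$ and assume that $2k+1\le D$. Let $\pi(\Delta)$ be the
fundamental group of the complex obtained by filling all cells of $\Delta$.
Let $\mathcal Y$ be the class of graphs $\Delta$ such that
$b_1(\Delta)\le D$, $d(\pi(\Delta))\le k$, and the map $\pi(\Delta)\to H$
given by the labels is onto. Folding a wedge of $k$ loops shows that
$\mathcal Y$ is non-empty.

Call a set $S$ of edges of $\Delta$ a {\it seed} if all edges can be obtained
from $S$ by repeating the following step: if at most $|c|/50$ positions of a
cell $c$ are occupied by edges not yet obtained, add these edges. Let
$w(\Delta)$ be the least size of a seed. We call $\Delta\in\mathcal Y$ {\it
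minimal} if it minimizes $w$ on $\mathcal Y$.

Let $\Delta$ be minimal. It has no vertices of degree $1$, since the edge at
such a vertex belongs to every seed and could be deleted.

Suppose that a cell $c$ of $\Delta$ contains a segment $\sigma$ with
$|\sigma|>|c|/50$. The edges of $\sigma$ are distinct, as the label of $c$ is
not a proper power. A cell that passes through an edge of $\sigma$ passes
through all of $\sigma$. By small cancellation, $c$ is the only such cell and
it does so only once. Deleting the edges and inner vertices of $\sigma$
therefore gives a graph $\Delta'\in\mathcal Y$ with
$\pi(\Delta')\cong\pi(\Delta)$. Let $S$ be a smallest seed of $\Delta$. Let
$Z$ be the set of edges added at the step that uses $c$, with $Z=\emptyset$
if there is no such step. Then $\sigma\setminus Z\subseteq S$, and
$(S\cup Z)\setminus\sigma$ is a seed of $\Delta'$ of size at most
$|S|+|Z|-|\sigma|<|S|$. This contradicts minimality.

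Thus $\Delta$ has no loose cells, so it has at most $b_1(\Delta)/2$ cells.
Abelianizing $\pi(\Delta)$, we get $b_1(\Delta)\le k+b_1(\Delta)/2$. Hence
\begin{equation}\label{small}
b_1(\Delta)\le 2k\quad\text{for every minimal }\Delta .
\end{equation}

Suppose now that a minimal graph $\Delta$ has a path labeled $U$, where $UV$
is a cyclic shift of some $r\in\mathcal R^{\pm1}$ and $|V|\le|r|/50$. Close
up this path by a new path labeled $V$ (if $V$ is empty, identify its ends),
and fold. Let $\Delta'$ be the result. Then $\pi(\Delta')$ is a quotient of
$\pi(\Delta)$, and $b_1(\Delta')\le 2k+1\le D$ by (\ref{small}). So
$\Delta'\in\mathcal Y$. The image of a seed of $\Delta$ is a seed of
$\Delta'$, and therefore $\Delta'$ is minimal too.

Fix a vertex $o$ of a minimal graph. For each $x\in X$ choose a reduced loop
at $o$ whose label $W_x$ equals $x$ in $H$. If $W_x$ is not the letter $x$,
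apply Greendlinger's lemma \cite[Theorem V.4.4]{LS} to the reduced form of
$W_xx^{-1}$. It shows that $W_x$ contains a subword $U$ of a cyclic shift of
some $r\in\mathcal R^{\pm1}$ with
$|U|\ge(1-3/200)|r|-1\ge(1-1/50)|r|$. After the operation of the previous
paragraph, $W_x$ can be replaced by a shorter word, and the other loops do
not get longer. After finitely many steps we reach a minimal graph in which
every letter of $X$ labels a loop at $o$. Its first Betti number is at least
$|X|>D$, a contradiction.
\end{proof}

Our construction uses a Kazhdan group with many alternating quotients. From
now on all actions are on the right.

\begin{lem}\label{kazh}
There are a finitely generated infinite group $K$, a finite subset
$B\subset K$, and finite $K$-sets $\Omega$ of unbounded size with the
following properties.
\begin{enumerate}
\item[(a)] $K$ acts on each $\Omega$ as the full group $\Alt(\Omega)$.
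\item[(b)] For each $k\in K\setminus\{1\}$, the proportion of points of
$\Omega$ fixed by $k$ tends to $0$ as $|\Omega|\to\infty$.
\item[(c)] The operator $|B|^{-1}\sum_{b\in B}b$ has norm at most $1/100$ in
every unitary representation of $K$ without non-zero invariant vectors.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p=11$. Let $K$ be the group of polynomial automorphisms of affine
$3$-space over $\F_p$ generated by the transvections
$x_1\mapsto x_1+x_2$, $x_2\mapsto x_2+x_3$, $x_3\mapsto x_3+x_1^2$. For a
prime $l\ge3$ and $q=p^l$, let $\Omega$ be the set of orbits of the Frobenius
map $\Phi$ on $\F_q^3\setminus\F_p^3$. Caprace and Kassabov proved that $K$
has property (T) and acts on $\Omega$ as $\Alt(\Omega)$; see
\cite[Theorem 1.1, Corollary 1.3(i)]{CK}.

To prove (b), suppose that $k\ne1$ fixes the $\Phi$-orbit of $v$. Since $k$
commutes with $\Phi$, one of $k^{\pm1}$ sends $v$ to $\Phi^j(v)$ for some
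$0\le j\le l/2$. The polynomial maps $k^{\pm1}$ and $\Phi^j$ are different,
because for $j>0$ the Jacobian of $\Phi^j$ vanishes. For large $q$ their
degrees are at most $\sqrt q$, so they agree on at most $q^{5/2}$ points.
Hence there are $O(lq^{5/2})=o(q^3)$ such $v$.

By (a) and (b), the centralizer of every $k\ne1$ has infinite index, since a
subgroup of finite index maps onto $\Alt(\Omega)$ for all large $\Omega$. Let
$S$ be a finite symmetric generating set of $K$ containing $1$. By (T), its
averaging operator has norm at most some $\theta<1$ in all the
representations considered in (c). Given a finite set $B'\subset K$, there is
$g\in K$ such that the products $bgs$, where $b\in B'$ and $s\in S$, are
pairwise distinct. Indeed, the unsuitable $g$ form finitely many cosets of
subgroups of infinite index, and these cannot cover $K$ by B.~H.~Neumann's
lemma. Replacing $B'$ by $B'gS$ multiplies the bound for the norm by
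$\theta$. Iterating, we obtain (c).
\end{proof}

Applying (c) to the regular representation shows that $|B|\ge10^4$. We fix
$b_*\in B$ and a generating set $k_1=1,k_2,\ldots,k_s$ of $K$. Let
$$
A=K\ast\langle a\rangle,\qquad C=F(f,t)\times\langle z\rangle,
$$
where $a$ and $z$ have infinite order and $F(f,t)$ is free. A {\it $u$-block}
is an element of $A$ of the form
$$
ab_*\cdot ab_1\cdot ab_2\cdots ab_u\cdot ab_*,\qquad
b_1,\ldots,b_u\in B\setminus\{b_*\}.
$$
We will choose elements
$$
w_j=v_j\,ak_j\in A,\qquad
c_j=[t^{m_j}ft^{-m_j},\,t^{-m_j}ft^{m_j}]\in C\qquad(j=1,2,\ldots),
$$
where $k_j\in K$ (for $j\le s$ it is the generator fixed above) and $v_j$ is
a product of $M_j$ pairwise distinct $u_j$-blocks. We require that $m_1>0$,
$u_1\ge5$, and
\begin{equation}\label{par}
\begin{gathered}
m_{j+1}>3m_j,\qquad u_{j+1}>u_j,\qquad M_j\ge(|B|/2)^{u_j},\\
12(u_j+3)|B|^2\,25^{-u_j}\le2^{-j-2}.
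\end{gathered}
\end{equation}
The word $w_j$ contains $\ell_j=M_j(u_j+2)+1$ letters $a$. Let
$$
\Gamma_k=\langle A,C\mid w_j=c_j,\ j\le k\rangle,\qquad
\Gamma=\langle A,C\mid w_j=c_j,\ j\ge1\rangle .
$$

The elements $c_j$ freely generate a subgroup of $C$. For $i\ne j$, at most
$\min\{u_i,u_j\}+3$ letters $a^{\pm1}$ of each factor cancel in $w_i^{-1}w_j$
or $w_iw_j^{-1}$, because the blocks have different lengths. None cancel in
$w_iw_j$, also when $i=j$. Therefore the elements $w_j$ freely generate a
subgroup of $A$ that meets every conjugate of $K$ trivially. In particular,
$\Gamma_k=A\ast_JC$ is an amalgam over
$J=\langle w_1,\ldots,w_k\rangle=\langle c_1,\ldots,c_k\rangle$.

The form of $c_j$ comes from a classical embedding trick \cite{NN}.

\begin{lem}\label{wr}
Let $x_1,x_2,\ldots$ be commutators in a group $S$. There is a homomorphism
from $C$ to the unrestricted wreath product $S\wr\Z$ that sends each $c_j$ to
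the function with value $x_j$ at $0$ and trivial values elsewhere. For
finitely many elements $x_1,\ldots,x_k$, one can replace $\Z$ by a finite
cyclic group.
\end{lem}

\begin{proof}
Let $x_j=[y_j,y_j']$. Let $\phi(m_j)=y_j$, $\phi(-m_j)=y_j'$, and let $\phi$
be trivial elsewhere. Send $f$ to $\phi$, $t$ to the shift, and $z$ to $1$.
Then $c_j$ goes to the function $i\mapsto[\phi(i+m_j),\phi(i-m_j)]$. By
(\ref{par}), $m_j$ and $-m_j$ are the only two of the numbers $\pm m_l$ that
differ by $2m_j$. So this function is trivial at all $i\ne0$. In the finite
case the same argument works modulo any integer greater than $4m_k$.
\end{proof}

Call a finite quotient of $\Gamma_k$ or $\Gamma$ {\it good} if $A$ and $K$
have the same image in it.

\begin{lem}\label{sep}
Let $P$ be a good quotient of $\Gamma_k$ and $1\ne\gamma\in\Gamma_k$. Then
$\Gamma_k\to P$ factors through a good quotient in which $\gamma$ is
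non-trivial.
\end{lem}

\begin{proof}
Either $\gamma\in J$, or $\gamma$ is an alternating product of syllables from
$A\setminus J$ and $C\setminus J$. By M.~Hall's theorem, $J$ is closed in the
profinite topology of $C$. So there is a homomorphism $\theta$ from $C$ to a
finite group that sends the $C$-syllables of $\gamma$ outside $\theta(J)$,
and does not kill $\gamma$ if $\gamma\in J$. Let $J'=J\cap\Ker\theta$, and
let $Y\ni1$ be a transversal of $J'$ in $J$. Let $Z$ consist of the elements
of $Y\setminus\{1\}$ and the elements $gy^{-1}$, where $g$ is an $A$-syllable
of $\gamma$ and $y\in Y$. Then $Z$ is finite and disjoint from $J'$.

Write the elements of $Z$ and finitely many generators of $J'$ as words in
$K\cup\{a^{\pm1}\}$. Trace these words in the $A$-set $J'\backslash A$,
starting at the point $J'$. Since $K$ acts freely on this set, the visited
points lie in a disjoint union $o_1F\sqcup\ldots\sqcup o_rF$, where
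$F\subset K$ is finite and the $o_i$ belong to distinct $K$-orbits.

By Lemma \ref{kazh}(b), every large enough $\Omega$ contains points
$\omega_1,\ldots,\omega_r$ such that all points $\omega_ih$, $h\in F$, are
distinct. The injection $o_ih\mapsto\omega_ih$ respects the $K$-steps of our
paths. The $a$-steps define a partial injection of $\Omega$, which we extend
to an even permutation. We get a homomorphism $A\to\Alt(\Omega)$ and a point
of $\Omega$ that is fixed by $J'$ and moved by all elements of $Z$.
Consequently, the kernel $J''$ of $J\to\Alt(\Omega)$ lies in $J'$, and no
$A$-syllable of $\gamma$ is sent into the image of $J$.

Every element of $\Alt(\Omega)$ is a commutator. So Lemma \ref{wr} gives a
homomorphism $\eta$ from $C$ to a finite group with $J\cap\Ker\eta=J''$. The
kernel of $\theta\times\eta$ on $J$ is also $J''$. Hence $\Gamma_k$ maps to
the amalgam of $\Alt(\Omega)$ and $(\theta\times\eta)(C)$ over $J/J''$. The
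image of $\gamma$ is non-trivial by the normal form theorem. An amalgam of
finite groups is residually finite, so it has a finite quotient $P'$ in which
$\Alt(\Omega)$ embeds and $\gamma$ survives.

We may assume that $\Alt(\Omega)$ is simple and larger than $P$. Then both
$A$ and $K$ map onto the direct product of $\Alt(\Omega)$ and the image of
$K$ in $P$. Thus the image of $\Gamma_k$ in $P\times P'$ is good.
\end{proof}

\begin{lem}\label{choice}
The elements $w_j$ and $c_j$ can be chosen so that $A$ embeds in $\Gamma$,
the group $\Gamma$ is residually finite, and all its finite quotients are
good.
\end{lem}

\begin{proof}
Let $A\ast C=\{\gamma_1,\gamma_2,\ldots\}$. Along with $w_j$ and $c_j$ we
construct good quotients $P_j$ of $\Gamma_j$, each mapping onto the previous
one. We take $P_j=\{1\}$ for $j\le s$.

Suppose that $P_{j-1}$ is given. If $j>s$, choose $k_j\in K$ such that
$ak_j=1$ in $P_{j-1}$; this is possible as $P_{j-1}$ is good. Choose $m_j$
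divisible by $j!\,|P_{j-1}|$ and large enough for (\ref{par}). Then $c_j$ is
trivial in $P_{j-1}$ and in every quotient of $C$ of order at most $j$.

Let $E$ be a finite quotient of $A$ through which $A\to P_{j-1}$ and all
homomorphisms from $A$ to groups of order at most $j$ factor. Sort the
$u_j$-blocks into classes according to their images in $E$. Discard fewer
than $|E|$ blocks from each class, so that the size of each class becomes
divisible by $|E|$. Let $v_j$ be the product of the remaining blocks, taken
class by class. Then $v_j=1$ in $E$ and $M_j\ge(|B|-1)^{u_j}-|E|^2$. So
(\ref{par}) holds if $u_j$ is large enough.

Both $w_j$ and $c_j$ are trivial in $P_{j-1}$, so $P_{j-1}$ is a quotient of
$\Gamma_j$. For $j>s$, we use Lemma \ref{sep} to choose $P_j$ such that those
of $\gamma_1,\ldots,\gamma_j$ that are non-trivial in $\Gamma_j$ remain
non-trivial in $P_j$.

Every $P_j$ is a quotient of $\Gamma$, so $\Gamma$ is residually finite. The
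group $A$ embeds in each $\Gamma_j$ and hence in $\Gamma$. In a quotient of
$\Gamma$ of order $j$ we have $ak_j=w_j=c_j=1$, so this quotient is good.
\end{proof}

\begin{lem}\label{low}
Let $G$ be $\Gamma$ or $\Gamma_k$, and let $P=G/N$ be a good quotient.
Suppose that $B$ maps injectively to $P$ and that the image $\overline K$ of
$K$ has order $n\ge1000$. Then $d(N)\ge|P|/500$.
\end{lem}

\begin{proof}
Take a letter $e_x$ for each $x\in P$. Label the $a$-edge of the Cayley graph
of $P$ issuing from $x$ by $e_x$, and give the $K$-edges and $C$-edges the
empty label. Let $r_{j,x}$ be the label of the path that starts at $x$ and
reads $w_j$. Let $H^*$ be the group with generators $e_x$ and relators
$r_{j,x}$, where $j$ runs over the indices of the relations of $G$. Reading
labels of loops at $1$ defines a homomorphism $N\to H^*$. It is onto, because
$P$ is good and so its $K$-edges and $C$-edges form a connected spanning
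subgraph.

The letters of $r_{j,x}$ are indexed by elements of $x\overline K$. Hence
$H^*$ is the free product of $|P|/n$ copies of
$$
H=\langle e_x\ (x\in\overline K)\mid r_{j,x}\ (x\in\overline K)\rangle .
$$
By Grushko's theorem, it suffices to show that $d(H)\ge n/500$. We do this by
applying Lemma \ref{rank} with $D=n/200$, which gives
$d(H)>n/400-1/2\ge n/500$.

Define the {\it type} of a pair $e_xe_y$ to be $(xa)^{-1}y\in\overline K$. A
{\it block word} is a positive word whose consecutive pairs have types
$b_*,b_1,\ldots,b_u,b_*$, where $u\ge2$ and $b_i\in B\setminus\{b_*\}$. The
types along the cyclic word $r_{j,x}$ are those prescribed by the blocks of
$v_j$, followed by one exceptional type, which stands between two copies of
$b_*$. So $r_{j,x}$ contains exactly $M_j$ block words, each of length
$u_j+3$. A block word occurring in a relator determines $j$ by its length,
its position by its types, and then $x$ by its first letter. Thus it occurs
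at only one place in the relators. Every subword of the cyclic word $r_{j,x}$
of length $3u_j$ contains a block word, and $3u_j\le\ell_j/200$. Hence the
small cancellation condition holds.

Let $\Delta$ be a graph with $b=b_1(\Delta)\le n/200$, without vertices of
degree $1$ and without loose cells. We may assume that it has a cell, so it
is neither a point nor a circle. Call vertices of degree at least $3$ {\it
branch vertices}, and maximal segments {\it arcs}. There are at most $3b$
arcs, and all degrees are at most $2b\le n/100$. A cell labeled $r_{j,x}$
contains $M_j$ {\it block paths}, that is, subpaths labeled by block words.
We count the cells in two groups.

{\it Case 1: at least half of the block paths of the cell lie inside arcs.}
The arcs traversed by the cell have length at most $\ell_j/50$, so each
contains at most $M_j/49$ of its block paths. An arc containing a block path
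of a cell is traversed by this cell only, and only once. Hence the cell has
at least $24$ arcs that no other cell uses. There are at most $3b/24=b/8$
such cells.

{\it Case 2: more than half of the block paths of the cell have a branch
vertex as an inner vertex.} Let $T_0$ be the $n\times n$ matrix with
$T_0(x,y)=1$ if $y\in xaB$, and $T_0(x,y)=0$ otherwise. By Lemma
\ref{kazh}(c), $T_0/|B|$ differs from the matrix with all entries $1/n$ by an
operator of norm at most $1/100$. So a submatrix of $T_0$ with at most
$n/100$ rows and columns has norm at most $|B|/50$.

Let $T$ be the $0$--$1$ matrix indexed by the positively oriented edges of
$\Delta$, with $T(e,e')=1$ exactly when $e'$ starts where $e$ ends and their
labels form a pair with type in $B$. Since $\Delta$ is folded, $T$ is, up to
the order of rows and columns, a direct sum of submatrices of $T_0$, one for
each vertex. Therefore $\|T\|\le|B|/50$.

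Let $u=u_j$. Let $E'$ be the set of edges that are among the first or last
$u+3$ edges of an arc, so that $|E'|\le6(u+3)b$. A block path of length $u+3$
with an inner branch vertex begins and ends with edges of $E'$. The number of
such paths is therefore at most
$$
\langle T^{u+2}{\bf 1}_{E'},{\bf 1}_{E'}\rangle\le6(u+3)b\,(|B|/50)^{u+2}.
$$
Each of them is a block path of at most one cell, at one position. By
(\ref{par}), the number of cells in Case 2 with a given $j$ is at most
$$
12(u+3)b\,(|B|/50)^{u+2}/M_j\le2^{-j-2}b .
$$

Altogether $\Delta$ has at most $b/8+b/4\le b/2$ cells, as required.
\end{proof}

It remains to bound the cost from above. The next lemma adapts the height
argument of \cite{OAI}. Let $\ell=\max\{\ell_1,\ldots,\ell_s\}$.

\begin{lem}\label{height}
Let $G$ be $\Gamma$ or $\Gamma_s$, with an essentially free p.m.p.\ action on
$X$. Suppose that $q>\ell$ and that there is a measurable map
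$h\colon X\to\Z/q\Z$ with $h(xa)=h(x)+1$ and $h(xk)=h(x)$ for all $k\in K$.
Then the cost of the action is at most $1+(s+1)(\ell+1)/q$.
\end{lem}

\begin{proof}
The group $C$ has fixed price $1$ \cite{G00}. Take a graphing of its orbit
relation of cost less than $1+\e$. Add the restrictions of
$a,k_1,\ldots,k_s$ to $h^{-1}\{0,\ldots,\ell\}$, a set of measure
$(\ell+1)/q$. Let $\sim$ be the equivalence relation generated by this
graphing.

We prove by induction on $i\le q$ that $\sim$ contains the $K$-edges at
heights $0,\ldots,i$ and the $a$-edges from heights $0,\ldots,i-1$. This is
clear for $i\le\ell$. Let $i>\ell$, $h(y)=i-1$, and $j\le s$. The path
reading $v_j$ from $x=yv_j^{-1}$ to $y$ stays at heights between $i-\ell_j$
and $i-1$, so $y\sim x$. As $w_j\in C$, we also have $x\sim xw_j=yak_j$. For
$j=1$ this gives $y\sim ya$, and then $ya\sim yak_j$ for all $j\le s$. Since
$k_1,\ldots,k_s$ generate $K$, the inductive step is complete. Thus $\sim$ is
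the orbit relation of $G$, and we let $\e\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strict}]
Let $\Gamma$ be as in Lemma \ref{choice}. Every finite index subgroup of
$\Gamma$ contains normal subgroups of arbitrarily large finite index to which
Lemma \ref{low} applies. By Lemma \ref{NS}(a), $\rg(\Gamma)\ge1/500$.

Let $q>\ell$ be odd, and let $S$ be the dihedral group of order $2q$ acting
on $\Z/q\Z$. Map $A$ to $S$ by sending $a$ to the translation by $1$ and $K$
to the identity. All translations are commutators in $S$. So Lemma \ref{wr}
extends this map to a homomorphism $\Gamma\to S\wr\Z$, under which $A$ goes
to the copy of $S$ at $0$. We obtain an action of $\Gamma$ on $(\Z/q\Z)^\Z$
preserving the uniform product measure. Its product with a Bernoulli action
is essentially free, and the coordinate at $0$ is a function $h$ as in Lemma
\ref{height}. Letting $q\to\infty$, we get $\cost(\Gamma)=1$. Finally,
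$\bt(\Gamma)=0$ by (\ref{ineq}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{chains}]
Consider the group $\Gamma_s$. By Lemma \ref{sep}, it has a chain of finite
index normal subgroups with trivial intersection and good quotients. By Lemma
\ref{low}, the rank gradient along this chain is at least $1/500$.

Now take a chain of normal subgroups that is cofinal among all finite index
subgroups. By \cite[Theorem 1]{AN}, the rank gradient along it is one less
than the cost of the action of $\Gamma_s$ on its profinite completion. For
every odd $q>\ell$, the finite version of Lemma \ref{wr} gives an action of
$\Gamma_s$ on a finite power of $\Z/q\Z$, with $A$ acting on the coordinate
at $0$ as in the previous proof. Composing an orbit map with this coordinate,
we get a function $h$ on the profinite completion as in Lemma \ref{height}.
Hence the cost is $1$, and the rank gradient along the second chain is zero.
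\end{proof}

\end{document}
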